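\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Dihedral rigidity in hyperbolic $n$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove dihedral rigidity for every compact convex polytope in the upper half space model of hyperbolic space, in every dimension, and we identify the cases of equality. This settles a conjecture of Chai and Wang. The manifold being compared only has to map to the polytope with nonzero degree, and it need not be spin. The Euclidean theorem is obtained in the same generality.
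\end{abstract}

\keywords{Dihedral rigidity, hyperbolic space, polyhedron, scalar curvature, Jang equation, contact angle, static potential.}
\subjclass{53C21, 53C23, 53C24.}

\maketitle

\section{Introduction}

Let $n\geq 2$. We realize hyperbolic $n$-space as $\R^n_+=\{x\in\R^n:x^1>0\}$ with the metric
\[
b=\tfrac{1}{(x^1)^2}\big((dx^1)^2+\cdots+(dx^n)^2\big).
\]
An affine hyperplane with Euclidean unit normal $N$ is umbilic for $b$, and its mean curvature in the direction of $N$ is $-(n-1)N^1$. By a \emph{reference polyhedron} we mean a compact convex polytope with nonempty interior,
\[
\bar P=\{x:\langle N_i,x\rangle\leq s_i\text{ for all }i\},\qquad |N_i|=1,
\]
where no inequality is redundant. Its facets $\bar F_i$ meet at the same angles for $b$ as for the Euclidean metric.

Our conventions are as follows. A face $F_i$ of a Riemannian polyhedron has outward unit normal $\nu_i$ and mean curvature $H_i=\Div_{F_i}\nu_i$, so that the boundary of a Euclidean ball has positive mean curvature. The dihedral angle is given by $\cos\measuredangle_{ij}=-\langle\nu_i,\nu_j\rangle$. It is only considered when $\bar F_i\cap\bar F_j$ has codimension two.

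Extending a conjecture of Gromov \cite{G1} on parabolic cubes, Chai and Wang proposed the following. They state it for $n=3$ and note that it makes sense in all dimensions.

\begin{conjecture}[{\cite[Conjecture 1.1]{CW}}]\label{conj}
Let $\bar P\subset\R^n_+$ be a reference polyhedron and let $(M,g)$ be diffeomorphic to $\bar P$. Suppose that
\begin{enumerate}
\item $R_g\geq-n(n-1)$ in $M$;
\item $H_i\geq-(n-1)N_i^1$ on each face $F_i$;
\item $\measuredangle_{ij}M\leq\measuredangle_{ij}\bar P$ along each edge.
\end{enumerate}
Then $(M,g)$ is isometric to $(\bar P,b)$.
\end{conjecture}

The conclusion has to be understood up to parallel displacement of the faces, since translating $\bar P$ in the $x^1$ direction preserves (1)--(3) and changes the volume.

The Euclidean counterpart of the conjecture was proved for some cones and prisms by Li \cite{Li1}, and by Brendle \cite{Br} and Brendle--Wang \cite{BW} for matching and for acute angles. The general case was treated with Dirac operators by Wang--Xie--Yu \cite{WXY1,WXY2} and by Bi \cite{Bi1}.

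In hyperbolic space, Li \cite{Li2} handled a class of parabolic prisms for $n\leq7$. Chai and Wang \cite{CW} handled three-dimensional tetrahedra and prisms with a base on a horosphere, under additional conditions on the angles. Wang and Xie \cite{WX} proved rigidity for all parabolic prisms in the spin setting. For more general domains they assume that the comparison map does not increase distances on the boundary, and they conclude that $g$ is hyperbolic when the domain has a horospherical top face. Chai and Wan \cite{CWan2} (see also \cite{CWan1}) allow any $\bar P$, but assume that $\langle\nu_i,\nu_j\rangle=\langle N_i,N_j\rangle$ wherever two faces meet.

We remove all of these restrictions, together with the assumption that $M$ is diffeomorphic to $\bar P$.

\begin{definition}\label{def}
Let $M'$ be an oriented $n$-manifold and let $\Phi:M'\to\R^n$ be a smooth map transverse to the relative interior of every face of $\bar P$. Suppose that $M=\Phi^{-1}(\bar P)$ is compact and connected, and that $\Phi$ has nonzero degree over the interior of $\bar P$. If $g$ is a smooth metric near $M$, we call $(M,g)$ a \emph{Riemannian polyhedron over $\bar P$}, with faces $F_i=\Phi^{-1}(\bar F_i)$.
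\end{definition}

The case $\Phi=\mathrm{id}$ is that of Conjecture \ref{conj}. The connected sum of $\bar P$ with any closed oriented manifold is another example. We say that a polytope $P'$ is \emph{parallel} to $\bar P$ if it has the same normal fan. This means that its facets have the same outward normals $N_i$, and that the same collections of facets meet.

\begin{theorem}\label{main}
Let $n\geq2$, let $\bar P\subset\R^n_+$ be any reference polyhedron, and let $(M,g)$ be a Riemannian polyhedron over $\bar P$ satisfying \textup{(1)--(3)}. Then there are a polytope $P'\subset\R^n_+$ parallel to $\bar P$ and an isometry $(M,g)\to(P',b)$ taking each $F_i$ to the facet with normal $N_i$.
\end{theorem}

\begin{theorem}\label{flat}
Let $(M,g)$ be a Riemannian polyhedron over $\bar P\subset\R^n$ satisfying $R_g\geq0$, $H_i\geq0$ and \textup{(3)}. Then $(M,g)$ is isometric to a Euclidean polytope parallel to $\bar P$, with the same correspondence of faces.
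\end{theorem}

\begin{remark}
The conclusion of Theorem \ref{main} cannot be strengthened: every polytope in $\R^n_+$ parallel to $\bar P$ has exactly the mean curvatures and the dihedral angles of $\bar P$. Theorem \ref{flat} is known for spin manifolds by the work cited above. To our knowledge it is new, for general $\bar P$, without that assumption.
\end{remark}

The proof has three parts.

(I) For domains with smooth boundary we reduce the comparison to Gromov's cube inequality. The contact angle is taken from a map to the sphere, as in the capillary method of \cite{G2,WWZ,WWXZ}. In place of capillary hypersurfaces, which may be singular, we use graphs solving the regularized Jang equation of Schoen--Yau \cite{SY} with a contact angle condition. A related use of prescribed mean curvature in place of minimal slicing appears in \cite{Bi2}, which builds on \cite{OAI}.

(II) We pass to polyhedra with the smoothing construction of Bi \cite{Bi1}. The outcome is a family of eigenvalue inequalities, Theorem \ref{spectral}.

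(III) We derive rigidity from these inequalities alone. They first produce a static potential $V$, then show that $V^{-2}g$ is Ricci flat, and finally produce $n$ affine functions. No foliation and no top face is needed.

The cube inequality (Theorem \ref{cube}) is the only scalar curvature obstruction that we quote. When $M$ is spin, and in particular for Conjecture \ref{conj}, the published versions \cite{WXY3,X} suffice. For nonspin $M$ we rely on the recent preprint of Bi--Zhu \cite{BZ}, or alternatively on \cite{Bi2}.

Section \ref{sec:exist} constructs the graphs and computes their curvature. Sections \ref{sec:smooth}, \ref{sec:non} and \ref{sec:rigid} carry out (I), (II) and (III). Appendix \ref{app} collects the formulas for graphs that we use.

\section{Existence and regularity}\label{sec:exist}

\subsection{The equation}

In this section $(X^m,g)$, $m\geq2$, is compact and connected, with nonempty smooth boundary and outward normal $\nu$. We are given smooth functions $h:X\to\R$ and $\gamma:\partial X\to(0,\pi)$, and a number $\tau>0$. Put $\sigma=-h/(m-1)$ and consider
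\begin{equation}\label{jang}
\begin{aligned}
\Div(w\nabla f)&=\tau f+\sigma(m-1+w^2)&&\text{in }X,\\
w\,\partial_\nu f&=\cos\gamma&&\text{on }\partial X,
\end{aligned}
\qquad w=(1+|\nabla f|^2)^{-1/2}.
\end{equation}
Let $\Gamma\subset X\times\R$ be the graph $t=f(x)$. Functions on $X$ are regarded as functions on $X\times\R$ independent of $t$. We use the following notation.
\begin{itemize}
\item $\nn=w(\nabla f-\partial_t)$ is the unit normal of $\Gamma$, and $v=\log w$.
\item $A=\nabla\nn$ is the second fundamental form of $\Gamma$, and $H=\tr A$ is the left side of the first equation in \eqref{jang}.
\item $\mu$ is the outward conormal of $\Gamma$, and $\eta$ is the unit normal of $\partial\Gamma$ in $\partial X\times\R$ such that $\nn=\cos\gamma\,\nu+\sin\gamma\,\eta$.
\end{itemize}
In computations on $\Gamma$, the operators $\nabla$, $\Div$ and $\Delta$ are those of $\Gamma$. For a solution of \eqref{jang}, formula \eqref{A1} gives
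\begin{equation}\label{dH}
\frac{\langle\nabla H,\nabla t\rangle}{w}=\frac{\tau(1-w^2)}{w}+(m-1+w^2)\partial_\nn\sigma-2\sigma A(\nabla t,\nabla t).
\end{equation}

\subsection{Existence}

\begin{proposition}\label{exist}
Problem \eqref{jang} has a solution $f\in C^\infty(X)$.
\end{proposition}

\begin{proof}
We first prove a priori estimates, in the manner of Korevaar \cite{Ko}. Constants may depend on $\tau$. Let $c_0=\max|\cos\gamma|<1$, and fix $d\in C^\infty(X)$ with $d=0$ and $\nabla d=\nu$ on $\partial X$.

Choose $K$ with $K(1+K^2)^{-1/2}>c_0$. At a boundary maximum of $f-Kd$ we would have $w\partial_\nu f>c_0$. The maximum is therefore interior, and there the equation gives $\tau f\leq C$. Arguing in the same way with $f+Kd$, we get $|f|\leq C$.

Next choose a vector field $E$ on $X$ with $|E|\leq c_0$ and $E=\cos\gamma\,\nu$ on $\partial X$. On $\Gamma$ set
\[
y=\langle\nn,E\rangle,\qquad \phi=-\log(1-y)+K'd.
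\]
Along $\partial\Gamma$ we have $y=\cos^2\gamma$ and $\partial_\mu y=\cos\gamma\sin\gamma\,A(\mu,\mu)+O(1)$, by \eqref{A3}. In view of \eqref{A4}, the terms containing $A(\mu,\mu)$ cancel in
\[
\partial_\mu(v+\phi)=K'\sin\gamma+O(1).
\]
For large $K'$ this is positive, so $v+\phi$ attains its minimum at an interior point. Since $\nabla H=O(1+|A|)$, formula \eqref{A3} gives
\[
\Delta\phi-|\nabla\phi|^2=\frac{\Delta y}{1-y}+O(1+|A|)=-\frac{y|A|^2}{1-y}+O(1+|A|).
\]
At the minimum $\nabla v=-\nabla\phi$, so \eqref{A2} and \eqref{dH} yield
\[
0\leq\Delta(v+\phi)=-\frac{\tau(1-w^2)}{w}-\frac{|A|^2}{1-y}+O(1+|A|).
\]
Hence $w\geq c>0$ at that point. As $\phi$ is bounded, $|\nabla f|\leq C$ everywhere.

With this bound, \eqref{jang} is a uniformly elliptic conormal problem. The $C^{1,\alpha}$ estimate \cite[Chapter 10]{LU} and Schauder theory bound all derivatives of $f$. The estimates are uniform when $(\sigma,\cos\gamma)$ is replaced by $(s\sigma,s\cos\gamma)$, $0\leq s\leq1$. The linearized problem has zeroth order coefficient $-\tau<0$ and an oblique boundary operator without zeroth order term, so it is invertible. The continuity method, starting from $f=0$ at $s=0$, gives the solution.
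\end{proof}

\subsection{A barrier}

Where the contact angle is nearly degenerate, the solution is forced to be large.

\begin{lemma}\label{barrier}
Let $K\subset O\subset\partial X$, with $K$ compact and $O$ open, and suppose that $H_{\partial X}+h\geq\delta>0$ on $O$. There is $\beta>0$, independent of $\tau$ and $\gamma$, such that if $\gamma\leq\beta$ on $O$, then every solution of \eqref{jang} satisfies
\[
f\geq\frac{\delta}{2\tau}-1\quad\text{on }K.
\]
If instead $H_{\partial X}-h\geq\delta$ and $\gamma\geq\pi-\beta$ on $O$, the same bound holds for $-f$.
\end{lemma}

\begin{proof}
The second statement follows from the first by the symmetry $(f,h,\gamma)\mapsto(-f,-h,\pi-\gamma)$.

Choose $\zeta\in C^\infty(\partial X)$ with $\zeta\leq1$, $\zeta=1$ on $K$ and $\{\zeta\geq0\}\subset O$, and having $0$ as a regular value. In collar coordinates $(x,r)$, where $r$ is the distance to $\partial X$, consider the compact set
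\[
D=\{(x,r,t):0\leq r\leq\varepsilon(\zeta(x)-t^2)\}.
\]
Let $\Sigma$ be the part of its boundary where $r=\varepsilon(\zeta-t^2)$, and let $\nn_\Sigma$ be the unit normal pointing into $D$. Then
\[
\Div_\Sigma\nn_\Sigma=H_{\partial X}+O(\varepsilon),\qquad\langle\nn_\Sigma,\partial_t\rangle=O(\varepsilon).
\]
Since $0$ is a regular value of $\zeta-t^2$, the angle between $\nn_\Sigma$ and $\nu$ along $\partial\Sigma$ is larger than some $\beta=\beta(\varepsilon)>0$.

Let $p$ be a minimum point of $f-t$ on $D$. It lies on $\Sigma$, since otherwise we could increase $t$. If $p\in\partial\Sigma$, the first order condition reads $\nn=c_1\nn_\Sigma-c_2\nu$ with $c_1,c_2\geq0$. The angle $\gamma$ between $\nn$ and $\nu$ then exceeds $\beta$, contrary to assumption. So $p$ is interior to $\Sigma$. There $\nn=\nn_\Sigma$, hence $w=O(\varepsilon)$, and the second order condition gives $H\geq\Div_\Sigma\nn_\Sigma$. By \eqref{jang},
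\[
\tau f(p)\geq H_{\partial X}+h-O(\varepsilon)\geq\delta/2
\]
if $\varepsilon$ was fixed small enough. Finally, $|t|\leq1$ on $D$, and $(x,0,0)\in D$ for $x\in K$.
\end{proof}

\subsection{The curvature of the graph}

The interior computation below is the Schoen--Yau identity \cite{SY}. The extra circle factor is the device of \cite{FS}.

\begin{proposition}\label{curv}
Let $f$ solve \eqref{jang}. There is a positive function $\rho\in C^\infty(X)$ such that the metric $\tilde g=g+df^2+\rho^2d\theta^2$ on $X\times\Sph^1$ satisfies
\begin{align}
R_{\tilde g}&\geq R_g+\tfrac{m}{m-1}h^2-2|\nabla h|_g-4|h|\,|\tau f|,\label{Rt}\\
\sin\gamma\,H_{\tilde g}&=H_{\partial X}+(h-\tau f)\cos\gamma+\eta(\gamma).\label{Ht}
\end{align}
Here $H_{\tilde g}$ is the mean curvature of $\partial X\times\Sph^1$.
\end{proposition}

\begin{proof}
We identify $\Gamma$ with $(X,g+df^2)$. Write $s=1-w^2$, $a=A(\nabla t,\nabla t)$ and $Z=\nabla v+\sigma w\nabla t$. The Gauss equation, \eqref{A2} and \eqref{dH} give
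\[
R_\Gamma-2\Delta v-2|\nabla v|^2=R_g+H^2+|A|^2+\frac{2\tau s}{w}+2(m-1+w^2)\partial_\nn\sigma-4\sigma a.
\]
By \eqref{A1},
\begin{gather*}
\Div(\sigma w\nabla t)=w^2\partial_\nn\sigma-\sigma a+\sigma w^2H,\\
\langle\sigma w\nabla t,\nabla v\rangle=-\sigma a,\qquad|\sigma w\nabla t|^2=\sigma^2w^2s.
\end{gather*}
The tensor $q=\sigma(g_\Gamma-dt^2)$ satisfies
\[
|A-q|^2=|A|^2-2\sigma H+2\sigma a+\sigma^2(m-1+w^4).
\]
Combining these with $H+\sigma s=\tau f+m\sigma$ and $s+w^2=1$, we obtain
\[
R_\Gamma-2\Div Z-2|Z|^2=R_g+(\tau f+m\sigma)^2-m\sigma^2+2(m-1)\partial_\nn\sigma+|A-q|^2+\frac{2\tau s}{w}.
\]
This is at least the right side of \eqref{Rt}.

Let $\rho>0$ be a first eigenfunction of the nonnegative form $\int_\Gamma|\nabla\varphi-\varphi Z|^2$. Then
\[
-\Delta\rho+(\Div Z+|Z|^2)\rho\geq0,\qquad\partial_\mu\rho=\langle Z,\mu\rangle\rho.
\]
Since $R_{\tilde g}=R_\Gamma-2\Delta\rho/\rho$, inequality \eqref{Rt} follows. On the boundary, \eqref{A4} gives
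\[
H_{\tilde g}=H_{\partial\Gamma}+\langle Z,\mu\rangle=H_{\partial\Gamma}+\partial_\mu v+\sigma w^2\cot\gamma.
\]
Now \eqref{Ht} follows from \eqref{A5} and $H-\sigma w^2=\tau f-h$.
\end{proof}

\section{Smooth domains}\label{sec:smooth}

The trace norm $\|L\|_{\tr}$ of a linear map is the sum of its singular values. Equivalently, it is the maximum of $\sum\langle La_l,b_l\rangle$ over orthonormal families $(a_l)$ and $(b_l)$.

\begin{theorem}\label{smooth}
Let $(\Omega^n,g)$ be compact, connected and oriented, with smooth boundary. Let $h:\Omega\to\R$ and $N:\partial\Omega\to\Sph^{n-1}$ be smooth, and let $e\in\Sph^{n-1}$. If
\[
R_g+\tfrac{n}{n-1}h^2-2|\nabla h|>0\ \text{ in }\Omega,\qquad H_{\partial\Omega}+h\langle N,e\rangle>\|dN\|_{\tr}\ \text{ on }\partial\Omega,
\]
then $\deg N=0$.
\end{theorem}

The case $h=0$ is contained in \cite[Theorem 2.1]{WWXZ}. For spin manifolds, closely related estimates are in \cite{CWan2}. We use Gromov's cube inequality \cite{G2} in the following form, where the value of the constant plays no role.

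\begin{theorem}[\cite{BZ,Bi2}; in the spin case \cite{WXY3,X}]\label{cube}
For each $d$ there is a constant $C_d$ with the following property. Let $Y^d$ be a compact connected oriented Riemannian manifold with boundary and with scalar curvature at least $\delta>0$. If a smooth map $(Y,\partial Y)\to([-1,1]^d,\partial[-1,1]^d)$ has nonzero degree, then the preimages of some pair of opposite faces are at distance at most $C_d/\sqrt\delta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{smooth}]
After a rotation, $e=e_1$. Fix $\delta>0$ such that the interior expression is at least $2\delta$, and fix any $T>0$. Write $\pi_jN=(N^{j+1},\dots,N^n)$, and set $h_0=h$ and $h_j=0$ for $j\geq1$.

For $0\leq j\leq n$ we construct a metric $g_j$ on $X_j=\Omega\times\T^j$ and smooth functions $f_1,\dots,f_j$ on $X_j$. Objects defined at one stage are pulled back to the later stages. With $G_j=\{|f_1|,\dots,|f_j|\leq T\}$ and $G_0=\Omega$, we require the following.
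\begin{enumerate}
\item[(a)] $df_i^2\leq g_j$ for $1\leq i\leq j$.
\item[(b)] If $j\geq1$, then $R_{g_j}\geq\delta$ on $G_j$.
\item[(c)] On $\partial X_j\cap G_j$ we have $\pi_jN\neq0$, and $\omega_j=\pi_jN/|\pi_jN|$ satisfies
\[
H_{g_j}+h_j\langle\omega_j,e_{j+1}\rangle>\|d\omega_j\|_{\tr}.
\]
For $j=n$ this means that $\partial X_n\cap G_n=\emptyset$.
\item[(d)] For $1\leq i\leq j$, we have $N^if_i>0$ at the points of $\partial X_j\cap G_{i-1}$ where $\pi_iN=0$.
\end{enumerate}
For $j=0$ these hold with $g_0=g$.

\emph{The inductive step.} Suppose that they hold for some $j<n$, and write $X$, $h$, $\omega$, $e$ for $X_j$, $h_j$, $\omega_j$, $e_{j+1}$. By compactness there are $\delta'>0$ and an open neighbourhood $O$ of $\partial X\cap G_j$ in $\partial X$ such that $\omega$ is smooth near $\overline O$ and
\[
H_{\partial X}+h\cos\gamma_0\geq\|d\omega\|_{\tr}+\delta'\quad\text{on }O,\qquad\text{where }\gamma_0=\arccos\langle\omega,e\rangle.
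\]
For small $\varepsilon>0$ put
\[
K_+=\partial X\cap G_j\cap\{\gamma_0\leq\varepsilon/2\},\qquad O_+=O\cap\{\gamma_0<\varepsilon\},
\]
and define $K_-$ and $O_-$ in the same way with $\pi-\gamma_0$. Then $H_{\partial X}\pm h\geq\delta'/2$ on $O_\pm$. Let $\beta<\varepsilon/2$ be admissible in Lemma \ref{barrier} for both pairs.

By rounding a piecewise linear function, choose a smooth $\vartheta:[0,\pi]\to(0,\pi)$ such that
\begin{gather*}
\vartheta(\pi-x)=\pi-\vartheta(x),\qquad0\leq\vartheta'\leq1+2\varepsilon,\qquad\vartheta=\beta\text{ on }[0,\varepsilon],\\
x-2\varepsilon\leq\vartheta(x)\leq x\quad\text{on }[\varepsilon/2,\pi/2].
\end{gather*}
The function $\vartheta\circ\gamma_0$ is smooth near $\overline O$. Extend it from $O$ to a smooth $\gamma:\partial X\to(0,\pi)$. Let $f_{j+1}$ solve \eqref{jang} on $(X,g_j)$, and let $g_{j+1}$ be the metric of Proposition \ref{curv}.

Property (a) is clear. Property (b) follows from \eqref{Rt} when $\tau$ is small. Note that the error term in \eqref{Rt} is present only for $j=0$. By Lemma \ref{barrier}, for small $\tau$ we also have $\pm f_{j+1}>T$ on $K_\pm$. This gives (d), and it shows that
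\[
\varepsilon/2<\gamma_0<\pi-\varepsilon/2\quad\text{on }\partial X_{j+1}\cap G_{j+1}.
\]
If $j=n-1$, then $\gamma_0$ only takes the values $0$ and $\pi$, so this set is empty, as required. Otherwise, near this set, $\omega=\cos\gamma_0\,e+\sin\gamma_0\,\omega_{j+1}$.

Regard $\omega$ as a map on $\partial X\times\R$, which does not change its trace norm. Take the singular vectors of $d\omega_{j+1}$ restricted to $T\partial\Gamma$, and adjoin the pair $(\eta,\pm\partial/\partial\gamma_0)$. Both families remain orthonormal, so
\[
\|d\omega\|_{\tr,g_j}\geq|\eta(\gamma_0)|+\sin\gamma_0\,\|d\omega_{j+1}\|_{\tr,g_{j+1}}.
\]
On the set in question we have $|\eta(\gamma)|\leq(1+2\varepsilon)|\eta(\gamma_0)|$, $\sin\gamma\leq\sin\gamma_0$ and $|\gamma-\gamma_0|\leq2\varepsilon$. Therefore \eqref{Ht} gives
\[
\sin\gamma\,\big(H_{g_{j+1}}-\|d\omega_{j+1}\|_{\tr}\big)\geq\delta'-2\varepsilon\sup_O\big(|h|+\|d\omega\|_{\tr}\big)-\tau T.
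\]
This is positive if first $\varepsilon$ and then $\tau$ is chosen small. So (c) holds.

\emph{The degree.} On $\partial X_n$ let $\Psi_j=(f_1,\dots,f_j,N^{j+1},\dots,N^n)$. The linear homotopy from $\Psi_{j-1}$ to $\Psi_j$ has no zero. Indeed, a zero would lie in $G_{j-1}$ and satisfy $\pi_jN=0$, and then the $j$th component is nonzero by (d). Hence $N$ is homotopic in $\R^n\setminus\{0\}$ to the boundary values of $F=(f_1,\dots,f_n)$.

Lift $g_n$ to $\Omega\times\R^n$. By periodicity the coordinates $\theta_i$ of $\R^n$ have gradients bounded by some $L$. The map
\[
\Xi=(F,\theta/L):\Omega\times\R^n\to\R^{2n}
\]
is proper and has $1$-Lipschitz components. The preimage of $[-T,T]^{2n}$ misses the boundary, the scalar curvature is at least $\delta$ on it, and the degree of $\Xi$ over this cube is $\pm\deg N$.

Suppose that $\deg N\neq0$. Choose a compact smooth domain in $\Xi^{-1}((-T,T)^{2n})$ whose interior contains $\Xi^{-1}([-T/2,T/2]^{2n})$. Compose each component of $\Xi$ with a smooth nondecreasing function that maps $(-T/2,T/2)$ onto $(-1,1)$ and equals $\pm1$ elsewhere. Theorem \ref{cube}, applied to a component of the domain with nonzero degree, gives $T\leq C_{2n}/\sqrt\delta$. Since $T$ was arbitrary, this is a contradiction.
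\end{proof}

\section{Dihedral non-rigidity}\label{sec:non}

From now on $(M,g)$ is a Riemannian polyhedron over $\bar P$, and $u_i=\langle N_i,\Phi\rangle-s_i$. By transversality, a point of $M$ lying over a face of codimension $l$ has a \emph{cone chart} $(y,z)\in\R^l\times\R^{n-l}$. In this chart the $u_i$ that vanish at the point are linear functions of $y$, and $M$ is the convex cone on which they are nonpositive. In particular $M$ is a Lipschitz domain with connected interior, stratified by the preimages of the open faces. Let $S_l$ be the union of the strata of codimension at least $l$. Using a partition of unity, fix a vector field $Y$ with $Yu_i>0$ on $F_i$ for all $i$.

For $0<k\leq\infty$ put
\[
a_k=\frac{4k}{k+1},\qquad c_k=\frac{n+k}{n+k-1},
\]
so that $a_\infty=4$ and $c_\infty=1$. For $h\in C^\infty(M)$ and $e\in\Sph^{n-1}$, define on $H^1(M)$ the form
\begin{equation}\label{Q}
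\begin{split}
Q_k(\varphi)={}&\int_M\Big(a_k|\nabla\varphi|^2+\big(R_g+c_kh^2-2|\nabla h|\big)\varphi^2\Big)\\
&+2\sum_i\int_{F_i}\big(H_i+h\langle N_i,e\rangle\big)\varphi^2.
\end{split}
\end{equation}

\begin{theorem}\label{spectral}
If $g$ satisfies the angle condition \textup{(3)}, then the lowest eigenvalue of $Q_k$ is nonpositive for all $k$, $h$ and $e$.
\end{theorem}

\subsection{A conformal change}

\begin{lemma}\label{conf}
Let $(\Omega,g)$ be compact, connected and oriented, with smooth boundary, and let $N:\partial\Omega\to\Sph^{n-1}$ be smooth with $\deg N\neq0$. Define a form on $\Omega$ as in \eqref{Q}, with boundary coefficient $H_{\partial\Omega}+h\langle N,e\rangle-\|dN\|_{\tr}$. Then its lowest eigenvalue is nonpositive.
\end{lemma}

\begin{proof}
Suppose not. Choose smooth functions
\[
p<R_g+c_kh^2-2|\nabla h|,\qquad q<H_{\partial\Omega}+h\langle N,e\rangle-\|dN\|_{\tr},
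\]
so close to these coefficients that the form with $p$ and $q$ is still positive. Its first eigenfunction $\rho>0$ satisfies $-a_k\Delta\rho+p\rho>0$ and $a_k\partial_\nu\rho+2q\rho=0$. Set
\[
u=\frac{a_k}{2(n-1)}\log\rho,\qquad\hat g=\exp(2u)g,\qquad\hat h=\exp(-u)h.
\]
The number $\beta=\frac{n}{n-1}-c_k$ is positive, and $(n-1)(n-2)+\beta^{-1}=4(n-1)^2/a_k$. Using $2|h||\nabla u|\leq\beta h^2+\beta^{-1}|\nabla u|^2$, we find
\begin{align*}
&\exp(2u)\big(R_{\hat g}+\tfrac{n}{n-1}\hat h^2-2|d\hat h|_{\hat g}\big)\\
&\quad=R_g-2(n-1)\Delta u-(n-1)(n-2)|\nabla u|^2+\tfrac{n}{n-1}h^2-2|\nabla h-h\nabla u|\\
&\quad>p-2(n-1)\Delta u-\tfrac{4(n-1)^2}{a_k}|\nabla u|^2=p-a_k\frac{\Delta\rho}{\rho}>0.
\end{align*}
On the boundary,
\[
\exp(u)\big(H_{\hat g}+\hat h\langle N,e\rangle-\|dN\|_{\tr,\hat g}\big)>q+(n-1)\partial_\nu u=0.
\]
This contradicts Theorem \ref{smooth}.
\end{proof}

\subsection{Rounding the edges}

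The following construction is due to Bi \cite[Section 2]{Bi1} when $M=\bar P$, and it builds on \cite{Br,BW}. We give a proof in the present setting.

\begin{lemma}\label{round}
Assume \textup{(3)}. There are connected smooth domains $\Omega_l\subset M$, closed sets $Z_l\subset\partial\Omega_l$, and smooth maps $N:\partial\Omega_l\to\Sph^{n-1}$ of degree $\deg\Phi$, with the following properties.
\begin{enumerate}
\item[(i)] The $\Omega_l$ are uniformly Lipschitz, and every compact subset of the interior of $M$ lies in $\Omega_l$ for large $l$.
\item[(ii)] Near each point of $\partial\Omega_l\setminus Z_l$, the domain $\Omega_l$ coincides with $M$, its boundary coincides with some $F_i$, and $N=N_i$. The area of $\partial M\setminus(\partial\Omega_l\setminus Z_l)$ tends to zero.
\item[(iii)] There are numbers $\varepsilon_l\to0$ such that, for all $\varphi\in H^1(\Omega_l)$,
\[
\int_{Z_l}\big(1+(\|dN\|_{\tr}-H_{\partial\Omega_l})_+\big)\varphi^2\leq\varepsilon_l\|\varphi\|^2_{H^1(\Omega_l)}.
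\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth convex function $\psi$ with $\psi=0$ on $(-\infty,-1]$, $\psi'>0$ on $(-1,\infty)$ and $\psi(0)=1$. For large $\lambda$ let
\[
\Omega=\Big\{\sum_i\psi(\lambda u_i)\leq1\Big\}\subset M.
\]
Constants $C$ and $c$ below are independent of $\lambda$ and of the parameter $\varepsilon$ introduced later.

\emph{The domain.} The defining function has gradient $\lambda\sum\psi'(\lambda u_i)\nabla u_i$. On $\partial\Omega$ the sum $\sum\psi'(\lambda u_i)$ lies between two positive constants. Pairing with $Y$, we see that the gradient has length comparable to $\lambda$ and that $\langle\nu,Y\rangle\geq c$. So in finitely many fixed flow boxes of $Y$, the hypersurfaces $\partial\Omega$ are graphs with uniformly bounded slope, converging to $\partial M$. Thus $\Omega$ is connected, and we have uniform $H^1$ extension operators and a uniform trace embedding $H^1(\Omega)\to L^p(\partial\Omega)$ for some $p>2$.

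The Hessian of the defining function is
\[
\lambda^2\sum\psi''(\lambda u_i)\,du_i^2+\lambda\sum\psi'(\lambda u_i)\nabla^2u_i.
\]
So the second fundamental form $\mathrm{II}$ of $\partial\Omega$ is the sum of a nonnegative tensor of size $O(\lambda)$ and a bounded tensor. Its operator norm satisfies
\begin{equation}\label{II}
|\mathrm{II}|\leq H_{\partial\Omega}+C\leq C'\lambda.
\end{equation}
In particular $H_{\partial\Omega}\geq-C$.

Let $r$ be the distance to $S_3$, with $r=\infty$ if $S_3$ is empty. Extension and Hardy's inequality in codimension at least three give $\int_\Omega\varphi^2r^{-2}\leq C\|\varphi\|^2_{H^1}$. Applying the divergence theorem to $\varphi^2Y/(r+s)$ and letting $s\downarrow0$, we obtain
\begin{equation}\label{hardy}
\int_{\partial\Omega}\frac{\varphi^2}{r}\leq C\|\varphi\|^2_{H^1(\Omega)}.
\end{equation}

\emph{The map away from $S_3$.} Given $\varepsilon>0$, choose a smooth logarithmic cutoff $0\leq\chi\leq1$ such that $\chi=0$ near $S_3$, $\chi=1$ where $r\geq\varepsilon$, and $|\nabla\chi|\leq\varepsilon/r$. Cover $M\cap\operatorname{supp}\chi$ by finitely many cone charts centred outside $S_3$. For large $\lambda$, near any point of $\partial\Omega\cap\operatorname{supp}\chi$ at most two of the $u_i$ exceed $-2/\lambda$. If only $u_i$ does, set $N^0=N_i$.

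If $u_i$ and $u_j$ do, then $\bar F_i\cap\bar F_j$ has codimension two, and the point is within $C_\varepsilon/\lambda$ of $F_i\cap F_j$. Extend $\nu_i$ as $\nabla u_i/|\nabla u_i|$, and likewise $\nu_j$. Let $\alpha$ be the angle between $\nu_i$ and $\nu_j$, and let $\bar\alpha$ be the angle between $N_i$ and $N_j$. Then $\alpha$ stays away from $0$ and $\pi$, and (3) gives $\alpha\geq\bar\alpha-C_\varepsilon/\lambda$.

The normal $\nu$ of $\partial\Omega$ lies on the arc from $\nu_i$ to $\nu_j$. Thus $\nu=\cos\vartheta\,\nu_i+\sin\vartheta\,\nu_i^\perp$ with $0\leq\vartheta\leq\alpha$, where $\nu_i^\perp$ is obtained from $\nu_j$ by orthonormalization. Differentiating gives $|d\vartheta|\leq|\mathrm{II}|+C_\varepsilon$. Let $N^0$ be the point at distance $\vartheta\bar\alpha/\alpha$ from $N_i$ on the arc from $N_i$ to $N_j$. This definition is symmetric in $i$ and $j$, and it gives $N_i$ where $u_j\leq-1/\lambda$. So $N^0$ is well defined and smooth. Its differential has rank at most one, and by \eqref{II},
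\[
\|dN^0\|_{\tr}\leq(1+C_\varepsilon/\lambda)|d\vartheta|+C_\varepsilon\leq H_{\partial\Omega}+C'_\varepsilon.
\]
Let $Z'\subset\partial\Omega$ be the set where at least two of the $u_i$ are $\geq-1/\lambda$. Off $Z'$, the boundary locally coincides with a face $F_i$, and $N^0=N_i$.

\emph{The map near $S_3$.} Fix an interior point $x_0$ of $\bar P$, and let $P_0=(\Phi-x_0)/|\Phi-x_0|$ on $\partial\Omega$. This map has degree $\deg\Phi$ and bounded derivative. Also $\langle P_0,N_i\rangle>0$ where $u_i\geq-2/\lambda$, so $\langle P_0,N^0\rangle>0$. Using the exponential map of the sphere, define
\[
N=\exp_{P_0}\big(\chi\exp_{P_0}^{-1}N^0\big),
\]
with $N=P_0$ outside $\operatorname{supp}\chi$. Then $N$ is smooth and homotopic to $P_0$. For fixed $P_0$ and $\chi$, the map $N^0\mapsto N$ is $1$-Lipschitz on the hemisphere centred at $P_0$, as one sees in polar coordinates. Its derivatives with respect to $P_0$ and $\chi$ are bounded. Therefore
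\[
\|dN\|_{\tr}-H_{\partial\Omega}\leq C+C'_\varepsilon\mathbf 1_{Z'}+C\varepsilon/r.
\]

Let $Z=Z'\cup(\partial\Omega\cap\{r\leq\varepsilon\})$. By H\"older's inequality and \eqref{hardy}, the integral in (iii) is at most
\[
C\big(|Z|^{1-2/p}+C'_\varepsilon|Z'|^{1-2/p}+\varepsilon\big)\|\varphi\|^2_{H^1(\Omega)}.
\]
As $\lambda\to\infty$, the set $Z'$ shrinks to $S_2$, so $|Z'|\to0$ by the uniform graph representation. For the same reason $|Z|\to0$ as $\varepsilon\to0$ and $\lambda\to\infty$. It remains to let $\varepsilon\to0$ along a sequence, and to choose $\lambda$ sufficiently large at each stage.
\end{proof}

\subsection{Proof of the comparison}

\begin{proof}[Proof of Theorem \ref{spectral}]
By Lemma \ref{conf} there are functions $\varphi_l$ on $\Omega_l$, of unit $L^2$ norm, on which the corresponding forms are nonpositive. Lemma \ref{round} and the uniform inequality
\[
\int_{\partial\Omega_l}\varphi^2\leq C\int_{\Omega_l}(\varphi^2+|\varphi||\nabla\varphi|)
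\]
show that the $\varphi_l$ are bounded in $H^1(\Omega_l)$. Extend them to a bounded sequence in $H^1(M)$. A subsequence converges to some $\varphi$, weakly in $H^1(M)$ and strongly in $L^2(M)$ and $L^2(\partial M)$. Then $\|\varphi\|_{L^2}=1$.

By (ii), the boundary integrals over $\partial\Omega_l\setminus Z_l$ converge to the boundary term of $Q_k(\varphi)$. By (iii), those over $Z_l$ have nonnegative lower limit. The Dirichlet integral is lower semicontinuous, so $Q_k(\varphi)\leq0$.
\end{proof}

\begin{corollary}\label{strict}
No metric on $M$ satisfies \textup{(3)} together with $R_g>-n(n-1)$ on $M$ and $H_i>-(n-1)N_i^1$ on every $F_i$.
\end{corollary}

\begin{proof}
Take $h=n-1$ and $e=e_1$. As $k\to0$ we have $c_kh^2\to n(n-1)$. So for such a metric all coefficients of $Q_k$ would be positive when $k$ is small.
\end{proof}

\section{Rigidity}\label{sec:rigid}

We use two standard facts. First, the lowest eigenvalue of $Q_k$ is simple. If the coefficients depend analytically on a parameter, then so does this eigenvalue, and the usual perturbation formulas apply \cite[Chapter VII]{Ka}.

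Second, suppose that a function $V$ on the interior of $M$ satisfies $\nabla^2V=VS$, where the tensor $S$ is smooth near $M$. Then $(V,dV)$ solves a linear ordinary differential equation along every curve. Integrating along segments from an interior point of a cone chart shows that $V$ extends smoothly across $\partial M$. Moreover, if $V$ and $dV$ vanish at one point of $M$, then $V\equiv0$.

We also recall that the linearized scalar curvature $R'$ has formal adjoint
\begin{equation}\label{adj}
(R')^*V=\nabla^2V-(\Delta V)g-V\Ric.
\end{equation}
The use of this operator in rigidity questions goes back to \cite{FM,Kz}.

\subsection{A static potential}

\begin{proposition}\label{static}
Assume \textup{(1)--(3)}. Then equality holds in \textup{(1)} and \textup{(2)}, and there is a smooth positive function $V$ on $M$ with
\begin{equation}\label{V}
\nabla^2V=V(\Ric+ng),\qquad\Delta V=nV,\qquad\partial_{\nu_i}V=-N_i^1V\ \text{ on }F_i.
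\end{equation}
\end{proposition}

\begin{proof}
Put $D=R_g+n(n-1)\geq0$ and $D_i=H_i+(n-1)N_i^1\geq0$. Consider variations $\dot g=2\varphi g+\xi$, where $\varphi\in C^\infty(M)$ and $\xi$ is compactly supported in the interior. They do not change the dihedral angles. The tuples
\[
\Big(sD+R'(\dot g),\ \big(2sD_i+2H_i'(\dot g)\big)_i\Big),\qquad s\in\R,
\]
form a linear subspace of $C(M)\oplus\bigoplus_iC(F_i)$.

No such tuple is strictly positive. Otherwise, for small $t>0$,
\[
R_{g+t\dot g}+n(n-1)=(1-st)D+t\big(sD+R'(\dot g)\big)+O(t^2)>0,
\]
and similarly on the faces, contradicting Corollary \ref{strict}. By the Hahn--Banach theorem, there are nonnegative measures $\mu$ on $M$ and $\mu_i$ on $F_i$, not all zero, which annihilate the subspace. In particular,
\begin{equation}\label{slack}
\int D\,d\mu=0,\qquad\int D_i\,d\mu_i=0.
\end{equation}

The variations $\xi$ show that $(R')^*\mu=0$ in the interior. The trace of this equation is elliptic. So in the interior $\mu=V\,d\!\vol$ with $V\geq0$ smooth, and
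\[
\nabla^2V=V\big(\Ric-\tfrac{R_g}{n-1}g\big).
\]
Hence $V$ is smooth on $M$. Set
\[
L\varphi=-\Delta\varphi-\tfrac{R_g}{n-1}\varphi,\qquad B_i\varphi=\partial_{\nu_i}\varphi-\tfrac{H_i}{n-1}\varphi.
\]
The conformal variations give $\int L\varphi\,d\mu+\sum\int B_i\varphi\,d\mu_i=0$. Since $LV=0$, Green's formula turns this into
\begin{equation}\label{green}
\int_{\partial M}L\varphi\,d\mu+\sum_i\int_{F_i}B_i\varphi\,(d\mu_i-V\,dA)+\sum_i\int_{F_i}\varphi\,B_iV\,dA=0.
\end{equation}
Let $\chi$ be any smooth function supported near a point of $F_i\setminus S_2$. Testing \eqref{green} successively with $\chi u_i^2$, $\chi u_i$ and $\chi$, we find
\[
\mu=0,\qquad\mu_i=V\,dA,\qquad B_iV=0\qquad\text{on }F_i\setminus S_2.
\]
What remains of \eqref{green} is
\[
\int_{S_2}L\varphi\,d\mu+\sum_i\int_{S_2\cap F_i}B_i\varphi\,d\mu_i=0.
\]

We claim that the measures vanish on $S_2$. If not, take a stratum of largest dimension that meets the supports of their restrictions to $S_2$, and a cone chart centred at a point $x$ of this intersection. Near $x$ the restrictions are supported in $\{y=0\}$. Testing with $\chi|y|^2$ shows that the restriction of $\mu$ vanishes near $x$. Next let $\ell(y)$ be the linear function whose gradient at $x$ is the component of $Y$ normal to the stratum. Then $\partial_{\nu_i}\ell>0$ near $x$ for every face through $x$. Testing with $\chi\ell$, where $\chi\geq0$, shows that the restrictions of all $\mu_i$ vanish near $x$. This is a contradiction, and the claim follows.

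Consequently $V\not\equiv0$. Suppose that $V(x)=0$ at some $x\in M$. Since $V\geq0$, the derivative of $V$ along the stratum of $x$ vanishes at $x$. So do the derivatives $\partial_{\nu_i}V$ for the faces through $x$, because $B_iV=0$. These directions span $T_xM'$, so $dV(x)=0$ and $V\equiv0$, which is false. Thus $V>0$. Now \eqref{slack} gives $D=0$ and $D_i=0$, and \eqref{V} follows.
\end{proof}

\subsection{Reduction to the Ricci flat case}

\begin{proposition}\label{ricci}
The function $V$ satisfies $\nabla^2V=Vg$ and $|\nabla V|=V$. The metric $g_0=V^{-2}g$ is Ricci flat and its faces have zero mean curvature. The function $1/V$ is harmonic for $g_0$, with $g_0$-normal derivative $N_i^1$ on $F_i$.
\end{proposition}

\begin{proof}
Take $k=1$, $h=n$ and $e=e_1$ in \eqref{Q}. By Proposition \ref{static},
\[
Q_1(\varphi)=2\int_M(|\nabla\varphi|^2+n\varphi^2)+2\sum_i\int_{F_i}N_i^1\varphi^2=2\int_MV^2|\nabla(\varphi/V)|^2.
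\]
So the lowest eigenvalue is zero, with eigenfunction $V$. If $\xi$ is compactly supported in the interior, Theorem \ref{spectral} shows that the lowest eigenvalue for $g+t\xi$ is nonpositive for both signs of $t$. Its derivative at $t=0$ therefore vanishes:
\[
\int_M\Big(V^2R'(\xi)-2\xi(\nabla V,\nabla V)+(|\nabla V|^2+nV^2)\tr\xi\Big)=0.
\]
By \eqref{adj} and $\Delta V=nV$, this says that
\[
2V\nabla^2V-V^2\Ric-(nV^2+|\nabla V|^2)g=0.
\]
Eliminating $\Ric$ with \eqref{V} gives $V\nabla^2V=|\nabla V|^2g$. Taking the trace gives $|\nabla V|=V$. Hence $\nabla^2V=Vg$ and $\Ric=-(n-1)g$.

The remaining statements follow from the conformal transformation laws:
\begin{align*}
\Ric_{g_0}&=\Ric+(n-2)\frac{\nabla^2V}{V}+\Big(\frac{\Delta V}{V}-(n-1)\frac{|\nabla V|^2}{V^2}\Big)g=0,\\
H_i(g_0)&=VH_i-(n-1)\partial_{\nu_i}V=0,\\
\Delta_{g_0}V^{-1}&=-\Delta V+n|\nabla V|^2/V=0,\qquad V\partial_{\nu_i}V^{-1}=N_i^1.\qedhere
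\end{align*}
\end{proof}

\subsection{Affine coordinates}

\begin{proposition}\label{affine}
Suppose that $g$ is Ricci flat, that all $H_i$ vanish, and that \textup{(3)} holds. Then there is an isometry $U$ from $(M,g)$ onto a Euclidean polytope parallel to $\bar P$, with $dU(\nu_i)=N_i$ on $F_i$.
\end{proposition}

\begin{proof}
Fix $e\in\Sph^{n-1}$, and let $N_e$ be the function on $\partial M$ equal to $\langle N_i,e\rangle$ on $F_i$. For $\zeta\in C^\infty(M)$ and $t\geq0$, the form $Q_\infty$ with $h=t\zeta$ is
\[
\int_M\big(4|\nabla\varphi|^2+(t^2\zeta^2-2t|\nabla\zeta|)\varphi^2\big)+2t\int_{\partial M}N_e\zeta\varphi^2.
\]
Its lowest eigenvalue $\lambda(t)$ is nonpositive, and $\lambda(0)=0$ with constant eigenfunction. The inequality $\lambda'(0)\leq0$ reads
\begin{equation}\label{first}
\int_{\partial M}N_e\zeta\leq\int_M|\nabla\zeta|.
\end{equation}
By density this holds for all $\zeta\in H^1(M)$. Taking $\zeta=\pm1$ gives $\int_{\partial M}N_e=0$. Hence there is a unique $U_e\in H^1(M)$ of mean zero which weakly solves
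\[
\Delta U_e=0,\qquad\partial_\nu U_e=N_e.
\]
Taking $\zeta=U_e$ in \eqref{first}, we get
\begin{equation}\label{upper}
\int_M|\nabla U_e|^2\leq\int_M|\nabla U_e|.
\end{equation}
For $\zeta=1$ we have $\lambda'(0)=0$, and the second order perturbation formula gives
\[
\tfrac12\lambda''(0)\vol(M)=\vol(M)+4\min_{\psi\in H^1}\Big(\int_M|\nabla\psi|^2+\int_{\partial M}N_e\psi\Big)=\vol(M)-\int_M|\nabla U_e|^2.
\]
This is nonpositive. Together with \eqref{upper}, it implies
\[
\int_M(|\nabla U_e|-1)^2\leq\vol(M)-\int_M|\nabla U_e|^2\leq0.
\]
So $|\nabla U_e|=1$. Bochner's formula now gives $\nabla^2U_e=0$, and in particular $U_e$ is smooth on $M$.

Let $U=(U_{e_1},\dots,U_{e_n})$. By linearity $U_e=\langle U,e\rangle$. Hence $dU$ is an isometry at every point of $M$, and the boundary condition says that $dU(\nu_i)=N_i$. It follows that $\langle U,N_i\rangle$ is locally constant on $F_i$.

Let $x\in M$. Near $U(x)$, the image of a neighbourhood of $x$ in $M$ is the closure of an open set whose boundary lies in finitely many hyperplanes through $U(x)$. It is therefore a cone with vertex $U(x)$, and so it agrees with its tangent cone
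\[
\{p:\langle N_i,p-U(x)\rangle\leq0\text{ whenever }x\in F_i\}.
\]
This cone is convex. Thus $U$ takes a shortest path in $M$ to a path which is locally straight, that is, to a segment of the same length. So $U$ preserves distances and has convex image.

The image is a polytope whose facets are the sets $U(F_i)$, with outward normals $N_i$. Since $\Phi$ has nonzero degree, it maps $M$ onto $\bar P$. Hence a collection of the $F_i$ has a common point exactly when the corresponding $\bar F_i$ do. So $U(M)$ is parallel to $\bar P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The metric $g_0=V^{-2}g$ has the same dihedral angles as $g$. By Proposition \ref{ricci}, we may apply Proposition \ref{affine} to it. We obtain an isometry $U$ from $(M,g_0)$ onto a Euclidean polytope $P'$ parallel to $\bar P$. The functions $1/V$ and $x^1\circ U$ are both harmonic for $g_0$ and have the same Neumann data. After translating $P'$ they are equal. Then $P'\subset\R^n_+$ and $g=V^2g_0=U^*b$.
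\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
For $h=0$ the form $Q_\infty$ is nonnegative. By Theorem \ref{spectral} its lowest eigenvalue is zero. This forces the eigenfunction to be constant, and $R_g=0$ and $H_i=0$. Varying the metric in the interior, as in the proof of Proposition \ref{ricci}, gives $(R')^*1=0$, that is, $\Ric=0$. Now apply Proposition \ref{affine}.
\end{proof}

\appendix

\section{Formulas for capillary graphs}\label{app}

We use the notation of Section \ref{sec:exist}. Let $B$ be the second fundamental form of $\partial X\times\R$, and let $H_{\partial\Gamma}$ be the mean curvature of $\partial\Gamma$ in $\Gamma$.

\begin{lemma}
Let $f$ be smooth, with $w\partial_\nu f=\cos\gamma$ on $\partial X$. Let $\sigma$ be a function and $E$ a vector field on $X$, and put $y=\langle\nn,E\rangle$. Then on $\Gamma$,
\begin{gather}
|\nabla t|^2=1-w^2,\quad\nabla w=-A(\nabla t),\quad\Delta t=Hw,\quad\langle\nabla\sigma,\nabla t\rangle=w\partial_\nn\sigma,\label{A1}\\
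\Delta v+|\nabla v|^2+|A|^2+\Ric(\nn,\nn)=-w^{-1}\langle\nabla H,\nabla t\rangle,\label{A2}\\
\nabla y=A(E^\top)+O(1),\qquad\Delta y=\langle\nabla H,E\rangle-|A|^2y+O(1+|A|),\label{A3}
\end{gather}
with error terms independent of $f$. Along $\partial\Gamma$,
\begin{gather}
\langle\nabla t,\mu\rangle=w\cot\gamma,\qquad\partial_\mu v=-\cot\gamma\,A(\mu,\mu)+\frac{B(\eta,\eta)+\eta(\gamma)}{\sin\gamma},\label{A4}\\
\sin\gamma\,(H_{\partial\Gamma}+\partial_\mu v)=H_{\partial X}-H\cos\gamma+\eta(\gamma).\label{A5}
\end{gather}
\end{lemma}

\begin{proof}
The field $\partial_t$ is parallel, $w=-\langle\nn,\partial_t\rangle$, and $\nabla t=\partial_t+w\nn$. This gives \eqref{A1}. For any ambient vector field $E$, the Codazzi equation gives
\[
\Delta\langle\nn,E\rangle=\langle\nabla H,E\rangle+\Ric(\nn,E^\top)-|A|^2\langle\nn,E\rangle+\mathcal E,
\]
where $\mathcal E=O(1+|A|)$ is linear in the first and second covariant derivatives of $E$. This proves \eqref{A3}. For $E=\partial_t$ we have $\mathcal E=0$ and $\Ric(\nn,E^\top)=w\Ric(\nn,\nn)$, which proves \eqref{A2}.

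Along $\partial\Gamma$ we have $\mu=\sin\gamma\,\nu-\cos\gamma\,\eta$ and $\nu=\cos\gamma\,\nn+\sin\gamma\,\mu$. Also $\langle\eta,\partial_t\rangle=-w/\sin\gamma$. Hence
\[
\xi=\partial_t+\frac{w}{\sin\gamma}\eta
\]
is tangent to $\partial\Gamma$, and $\nabla t=\xi+w\cot\gamma\,\mu$. Differentiate $\langle\nn,\nu\rangle=\cos\gamma$ along $\xi$. Since $\partial_t\gamma=0$ and $B(\partial_t,\cdot)=0$, we get
\[
A(\xi,\mu)=-\xi(\gamma)-B(\xi,\eta)=-\frac{w}{\sin\gamma}\big(\eta(\gamma)+B(\eta,\eta)\big).
\]
As $\partial_\mu w=-A(\xi,\mu)-w\cot\gamma\,A(\mu,\mu)$, formula \eqref{A4} follows. Finally, taking the divergence of $\nu=\cos\gamma\,\nn+\sin\gamma\,\mu$ along $\partial\Gamma$ gives
\[
H_{\partial X}-B(\eta,\eta)=\cos\gamma\,\big(H-A(\mu,\mu)\big)+\sin\gamma\,H_{\partial\Gamma}.
\]
Combining this with \eqref{A4} proves \eqref{A5}.
\end{proof}

\begin{thebibliography}{WWXZ26}

\bibitem[Bi26a]{Bi1} Y. Bi, \emph{Dihedral rigidity for convex polytopes by smooth approximation}, arXiv:2608.06320.

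\bibitem[Bi26b]{Bi2} Y. Bi, \emph{A note on the cube inequality}, arXiv:2610.28390.

\bibitem[BZ26]{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem[Bre24]{Br} S. Brendle, \emph{Scalar curvature rigidity of convex polytopes}, Invent. Math. 235 (2024).

\bibitem[BW23]{BW} S. Brendle and Y. Wang, \emph{On Gromov's rigidity theorem for polytopes with acute angles}, preprint, 2023.

\bibitem[CWan23]{CWan1} X. Chai and X. Wan, \emph{Scalar curvature rigidity of parabolic convex polytopes in hyperbolic space}, arXiv:2312.16022.

\bibitem[CWan24]{CWan2} X. Chai and X. Wan, \emph{Scalar curvature rigidity of domains in a warped product}, arXiv:2407.10212.

\bibitem[CW22]{CW} X. Chai and G. Wang, \emph{Dihedral rigidity in hyperbolic 3-space}, arXiv:2208.03859.

\bibitem[FM75]{FM} A. Fischer and J. Marsden, \emph{Deformations of the scalar curvature}, Duke Math. J. 42 (1975).

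\bibitem[FCS80]{FS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).

\bibitem[Gro14]{G1} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem[Gro19]{G2} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem[Kat76]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem[Kaz82]{Kz} J. Kazdan, \emph{Deformation to positive scalar curvature on complete manifolds}, Math. Ann. 261 (1982).

\bibitem[Kor88]{Ko} N. Korevaar, \emph{Maximum principle gradient estimates for the capillary problem}, Comm. Partial Differential Equations 13 (1988).

\bibitem[LU68]{LU} O. Ladyzhenskaya and N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

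\bibitem[Li20a]{Li1} C. Li, \emph{A polyhedron comparison theorem for 3-manifolds with positive scalar curvature}, Invent. Math. 219 (2020).

\bibitem[Li20b]{Li2} C. Li, \emph{Dihedral rigidity of parabolic polyhedrons in hyperbolic spaces}, SIGMA 16 (2020); arXiv:2007.12563.

\bibitem[Ope26]{OAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, 2026, github.com/openai/math.

\bibitem[SY81]{SY} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981).

\bibitem[WWXZ26]{WWXZ} G. Wang, J. Wang, Z. Xie and B. Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem[WWZ24]{WWZ} J. Wang, Z. Wang and B. Zhu, \emph{Scalar-mean rigidity theorem for compact manifolds with boundary}, preprint, 2024.

\bibitem[WX23]{WX} J. Wang and Z. Xie, \emph{Dihedral rigidity for submanifolds of warped product manifolds}, arXiv:2303.13492.

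\bibitem[WXY21]{WXY1} J. Wang, Z. Xie and G. Yu, \emph{On Gromov's dihedral extremality and rigidity conjectures}, arXiv:2112.01510.

\bibitem[WXY24]{WXY3} J. Wang, Z. Xie and G. Yu, \emph{A proof of Gromov's cube inequality on scalar curvature}, J. Differential Geom. 128 (2024); arXiv:2105.12054.

\bibitem[WXY26]{WXY2} J. Wang, Z. Xie and G. Yu, \emph{Gromov's dihedral rigidity conjecture in dimension three}, arXiv:2606.30130.

\bibitem[Xie23]{X} Z. Xie, \emph{A quantitative relative index theorem and Gromov's conjectures on positive scalar curvature}, J. Noncommut. Geom. 17 (2023); arXiv:2103.14498.

\end{thebibliography}

\end{document}
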